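\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Nonlinear images with arbitrary rotations]{Fourier decay for nonlinear images of self-similar and self-conformal measures with arbitrary rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42A38 (primary), 28A80, 42B20 (secondary)}
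\keywords{Fourier decay, self-similar measures, self-conformal measures, Gibbs measures, van der Corput lemma}

\begin{document}

\begin{abstract}
We prove that an analytic image of a self-similar measure on $\RR^k$ has polynomial Fourier decay whenever neither the measure nor the graph of the map lies in a hyperplane. The map need only be defined on a connected neighbourhood of the support, and the rotations are arbitrary. This confirms a conjecture of Banaji and Yu. The method applies to Gibbs measures of analytic conformal iterated function systems in every dimension, without separation conditions. For systems not conjugate to linear ones, it determines exactly which analytic images have polynomial decay, and it settles two further conjectures of the same authors. The key step shows that slow decay forces the second derivatives of the rescaled phases to concentrate, together with the first.
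\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fourier decay of nonlinear images}
Write $e(t)=e^{-2\pi it}$ and $\widehat\nu(\xi)=\int e(\langle\xi,x\rangle)\,d\nu(x)$. A probability measure $\nu$ has \emph{polynomial Fourier decay on a set $S$} if $|\widehat\nu(\xi)|\le C|\xi|^{-\sigma}$ for some $C,\sigma>0$ and all nonzero $\xi\in S$. We omit $S$ when it is the whole space. The image of a measure $\mu$ under a map $f$ is denoted by $\mu_f$. The following question goes back to Kaufman~\cite{Kau}.

\begin{ques}\label{q:main}
For which self-similar measures $\mu$ on $\RR^k$ and which real analytic maps $f$ into $\RR^d$ does $\mu_f$ have polynomial Fourier decay?
\end{ques}

Let $\mu$ be generated by similarities $g_i(x)=\rho_iO_ix+t_i$ and positive weights, and let $G$ be the group generated by the orthogonal matrices $O_i$. After restricting to the affine span of the support, we may suppose that $\mu$ is \emph{affinely irreducible}, that is, not supported in a hyperplane. Let $f$ be analytic on a connected open neighbourhood of $\supp\mu$, and put $f_\xi=\langle\xi,f\rangle$. The map $f$ is \emph{non-trapped} if no $f_\xi$ with $\xi\ne0$ is constant. This is clearly necessary for decay. It is \emph{non-degenerate} if no such $f_\xi$ is affine.

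Banaji and Yu~\cite[Theorems~1.3 and~3.1]{BY} proved polynomial decay for non-degenerate $f$ under any one of three extra hypotheses:
\begin{itemize}
\item $f$ is analytic on all of $\RR^k$;
\item no $|\nabla f_\xi|$ with $\xi\neq0$ is constant;
\item the semigroup generated by the $O_i$ grows subexponentially, in which case the system is called \emph{non-expanding}.
\end{itemize}
They also treated non-trapped $f$ when $\mu$ itself has polynomial decay. They conjecture that non-degeneracy alone is enough; see \cite[Conjecture~5.10]{BYq} and \cite[Remark~3.2]{BY}.

Our first theorem proves this, and also covers maps with affine components. Define the linear subspace
\[
W_f=\{\nabla f_\xi:\ \xi\in\RR^d,\ f_\xi\text{ is affine}\}\subseteq\RR^k .
\]

\begin{thm}\label{t:main}
Let $\mu$ be an affinely irreducible self-similar measure on $\RR^k$. Let $f$ be a non-trapped analytic map from a connected open neighbourhood of $\supp\mu$ to $\RR^d$.
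\begin{enumerate}
\item If $f$ is non-degenerate, then $\mu_f$ has polynomial Fourier decay.
\item More generally, $\mu_f$ has polynomial Fourier decay whenever $\mu$ has polynomial Fourier decay on $\bigcup_{O\in G}OW_f$.
\item Suppose that the subspace $W_f$ has a finite $G$-orbit. Then $\mu_f$ has polynomial Fourier decay if and only if $\mu$ has polynomial Fourier decay on $W_f$.
\end{enumerate}
\end{thm}

\begin{rem}
Part (2) contains \cite[Theorems~1.3 and~3.1]{BY}. A disconnected domain is handled by splitting $\mu$ into finitely many small copies of itself. Part (1) applies to $x\mapsto|x-y|$ for $k\ge2$ and $y\notin\supp\mu$, a case raised in \cite[Section~8]{BY}. Part (3) answers Question~\ref{q:main} in terms of $\widehat\mu$ whenever $G$ is finite. We do not obtain a necessary and sufficient condition when the orbit of $W_f$ is infinite; see Section~\ref{s:open}.
\end{rem}

\subsection{Self-conformal measures}
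Our method does not need the iterated function system (IFS) to be affine. Conformal IFSs, their Gibbs measures and conjugacy to linear are defined in Section~\ref{ss:ifs}. Self-similar and self-conformal measures are examples of Gibbs measures. A \emph{piece} of a set means a non-empty relatively open subset.

\begin{thm}\label{t:conf}
Let $\mu$ be a Gibbs measure for a conformal IFS on $\RR^k$ with attractor $X$, and let $f$ be an analytic map from a neighbourhood of $X$ to $\RR^d$.
\begin{enumerate}
\item Suppose that the IFS is not conjugate to linear. Then $\mu_f$ has polynomial Fourier decay if and only if no $f_\xi$ with $\xi\ne0$ is constant on a piece of $X$.
\item Suppose that $h$ conjugates the IFS to a linear one. If no $f_\xi\circ h^{-1}$ with $\xi\ne0$ agrees with an affine function on a piece of $h(X)$, then $\mu_f$ has polynomial Fourier decay.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:conf}
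Let $\mu$ be a Gibbs measure for a conformal IFS on $\RR^k$ which contains a non-affine map. Assume that every hyperplane has $\mu$-measure zero. Then $\mu$ has polynomial Fourier decay, except possibly when $k=2$, the IFS is conjugate to linear, and the attractor lies in an analytic curve.
\end{cor}

The exception is needed, as a Cantor measure on a parabola shows \cite[Section~7.1]{BY}. The case $k=2$ of the corollary proves \cite[Conjecture~8.1]{BY}, and the case $k\ge3$ proves \cite[Conjecture~8.2]{BY}. No result in this paper assumes a separation condition.

\subsection*{Structure of the paper}
Section~\ref{s:prelim} contains definitions and earlier work. Section~\ref{s:ideas} states a van der Corput estimate for smooth phases, Theorem~\ref{t:vdc}, and its two ingredients. Section~\ref{s:proof} derives the estimate from the ingredients, which are proved in Sections~\ref{s:loj} and~\ref{s:flat}. Section~\ref{s:conformal} deduces the results above, and Section~\ref{s:open} describes what remains open.

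\section{Preliminaries and background literature}\label{s:prelim}

\subsection{General notation}
The symbols $\ll$, $\asymp$ and $O(\cdot)$ have their usual meaning. Implicit constants may depend on the system and the measure, but never on a word. The open $t$-neighbourhood of a set $H$ is $H^{(t)}$. Matrices carry the Hilbert--Schmidt norm. Words are finite, possibly empty, strings over a finite alphabet $I$ containing the letter $1$. For $w=i_1\dots i_n$ we write $|w|=n$ and $g_w=g_{i_1}\circ\dots\circ g_{i_n}$.

\subsection{Conformal systems and Gibbs measures}\label{ss:ifs}
Let $U\subset\RR^k$ be bounded, open and connected. A map $g\colon U\to\RR^k$ is \emph{conformal} if it is injective and real analytic, and each $Dg(x)$ is an orthogonal matrix times a positive number $|g'(x)|$. Such a map is holomorphic or antiholomorphic when $k=2$. It is a M\"obius map when $k\ge3$, by Liouville's theorem.

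A \emph{conformal IFS} is a family $\{g_i\}_{i\in I}$ of conformal maps with $\overline{g_i(U)}\subset U$, with $\sup_U|g_i'|<1$, and with no common fixed point. Let $X$ be its attractor, let $X_w=g_w(X)$, and let $\pi\colon I^{\mathbb N}\to X$ be the coding map. The IFS is \emph{conjugate to linear} if there is a conformal $h\colon U\to\RR^k$ such that every $h\circ g_i\circ h^{-1}$ is the restriction of a similarity.

Let $\mathbb P$ be a probability measure on $I^{\mathbb N}$ whose cylinder weights $p_w$ are positive and satisfy
\begin{equation}\label{e:gibbs}
\Big|\log\frac{p_{wuv}\,p_u}{p_{wu}\,p_{uv}}\Big|\ll\theta^{|u|}\qquad\text{for all words }w,u,v,
\end{equation}
for some $\theta\in(0,1)$. We call $\mu=\mathbb P_\pi$ a \emph{Gibbs measure}. Condition \eqref{e:gibbs} holds for Bernoulli measures, which give the self-similar and self-conformal measures. It also holds for the Gibbs states of H\"older potentials~\cite{Bow}.

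Let $\mu^w$ be the image under $\pi$ of $\mathbb P$ conditioned on the cylinder of $w$. It is a probability measure on $X_w$. From \eqref{e:gibbs} we get
\begin{equation}\label{e:quasi}
p_{wu}\asymp p_wp_u,\qquad \|\mu^{wu}-(\mu^u)_{g_w}\|_{\mathrm{TV}}\ll\theta^{|u|}.
\end{equation}

\subsection{Regular systems}
We shall change coordinates and restrict to subspaces, so we isolate the properties that survive these operations.

\begin{defn}
A \emph{regular system} on $\RR^k$ consists of a bounded open set $V$, smooth maps $g_i\colon V\to V$ whose derivatives are positive multiples of orthogonal matrices, a non-empty compact set $X=\bigcup_ig_i(X)\subset V$, and numbers $r_w>0$. For some $0<\theta_0<\theta_1<1$ and $K\ge1$ we require:
\begin{itemize}
\item[(R1)] $r_\varnothing=1$ and $\theta_0r_w\le r_{wi}\le\theta_1r_w$;
\item[(R2)] $|g_w'|\asymp r_w$ and $|D^2g_w|+|D^3g_w|\ll r_w$ on $V$, and $\diam g_w(V)\le Kr_w$;
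\item[(R3)] no piece of $X$ lies in a $C^1$ hypersurface. (For $k=1$ this means that $X$ has no isolated point.)
\end{itemize}
Put $N_w=\nabla\log|g_w'|$. The system is \emph{linear} if every $g_i$ is the restriction of a similarity. It is \emph{nonlinear} if $g_1$ is the restriction of a similarity and some $N_i$ is not identically zero on $X$.
\end{defn}

A conformal IFS satisfies (R1) and (R2) with $r_w=\sup_V|g_w'|$, where $V$ is any connected open set with $\bigcup_i\overline{g_i(U)}\subset V\Subset U$. These are the standard bounded distortion estimates, obtained from the chain rule by summing geometric series. Proposition~\ref{p:normal} will turn every conformal IFS into a linear or a nonlinear regular system.

Gibbs measures of regular systems are defined as before. Fix $x_0\in X$ and put $x_w=g_w(x_0)$. For a word $v$ and $0<t\le r_v$, let $\cW_v(t)$ be the set of minimal extensions $w$ of $v$ with $r_w\le t$. Then
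\[
\theta_0t<r_w\le t\quad(w\in\cW_v(t)),\qquad \mu^v=\sum_{w\in\cW_v(t)}\frac{p_w}{p_v}\,\mu^w .
\]
We abbreviate $\cW_\varnothing(t)$ to $\cW(t)$.

\subsection{Fourier decay of nonlinear images}
On the line, Kaufman's theorem was extended to homogeneous self-similar measures in~\cite{MS}, and to all non-atomic ones in~\cite{ACWW,BB}. Algom and Khalil~\cite{AK} treated images of these measures on curves. The papers \cite{BYq,BY} study general $k$, and \cite{BY} is the closest predecessor of this work.

\subsection{Self-conformal measures}
For systems not conjugate to linear, polynomial decay was proved on the line in~\cite{AHW1,BS}. It was proved in~\cite{AHW2} for holomorphic systems on a disc whose attractor is not in an analytic curve. Baker, Khalil and Sahlsten~\cite{BKS} treat Gibbs measures in all dimensions, assuming strong separation, affine non-concentration and a non-integrability condition in every direction. They allow $C^2$ maps and subshifts, which we do not. These proofs use spectral gaps for twisted transfer operators, whereas ours does not.

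\section{Proof ideas and further results}\label{s:ideas}

In Sections~\ref{s:ideas}--\ref{s:flat}, $\mu$ is a Gibbs measure for a regular system on $\RR^k$.

\subsection{A van der Corput estimate}
The results of the introduction come from the following statement about smooth phases of finite type.

\begin{thm}\label{t:vdc}
For each integer $s\ge2$ there is $\sigma=\sigma(\mu,s)>0$ with the following property. Let $A,\lambda\ge1$ and $b\in\RR^k$. Let $\psi\colon\RR^k\to\RR$ be smooth, with all derivatives of orders $1,\dots,2s+1$ bounded by $A$. Then
\[
\Big|\int e\big(\langle b,x\rangle+\lambda\psi(x)\big)\,d\mu(x)\Big|\ll_{A,s}\lambda^{-\sigma}
\]
in each of these cases:
\begin{enumerate}
\item the system is linear, $\max_{2\le|\gamma|\le s}|\partial^\gamma\psi|\ge1/A$ on $X$, and $|b|\le\lambda^{1+\sigma}$;
\item the system is linear and non-expanding, $\psi$ is as in \textup{(1)}, and $b$ is arbitrary;
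\item the system is nonlinear, $\max_{1\le|\gamma|\le s}|\partial^\gamma\psi|\ge1/A$ on $X$, and $b=0$.
\end{enumerate}
\end{thm}

Taking $\psi=f_\xi$ with $|\xi|=1$ gives bounds for the lift of $\mu$ to the graph of $f$. In this form, case (1) removes the non-expanding hypothesis from \cite[Theorem~3.3]{BY}. Case (2) makes the constant in that theorem uniform, as was done for $k=1$ in \cite[Proposition~1.5]{AK}.

\subsection{The idea of the proof}
We follow Kaufman's scheme, in the general form set out in~\cite{BKS}. Put $\phi_w=\phi\circ g_w$. The integral of $e(\lambda\phi)$ is bounded by an average of Fourier transforms of small parts of $\mu$ at the frequencies $\lambda\nabla\phi_w(x)$. These transforms are small outside a sparse set, so it suffices to show that $\nabla\phi_w(x)$ does not concentrate as $w$ varies. For expanding systems, \cite{BY} does this by looking at the length of the vector, which ignores the rotation. That fails when $|\nabla\phi|$ is constant.

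Our new step is to test a single word $w$ at $k+1$ nearby points. Slow decay then forces the Hessian $\nabla^2\phi_w(x)$ to concentrate as well. Its trace is a second quantity which ignores the rotation. By Bochner's identity, $|\nabla\phi|$ and $\Delta\phi$ cannot both be constant unless $\phi$ is affine. For a nonlinear system, the gradient and the Hessian together approximately determine $N_w(x)$, and it is elementary that $N_w(x)$ does not concentrate.

\subsection{A \L ojasiewicz inequality}
The first ingredient is a version of \cite[Theorem~3.7]{BY} for regular systems and smooth functions. It is in the spirit of~\cite{KLW}.

\begin{thm}\label{t:loj}
There is $\alpha>0$ such that the following hold.
\begin{enumerate}
\item For all words $w$, affine hyperplanes $H$ and $t>0$, we have $\mu^w(H^{(tr_w)})\ll t^\alpha$.
\item Let $s\ge1$, and let $F\colon\RR^k\to\RR^l$ be smooth, with derivatives of orders $1,\dots,s+1$ bounded by $A$. If $0<t<1$ and $\max_{|\gamma|\le s}|\partial^\gamma F|>t^{3^{-s}}$ on $X$, then
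\[
\mu\{|F|\le t\}\ll_{A,s,l}t^{\beta_s},\qquad\text{where }\beta_s=3^{-s}\alpha/2 .
\]
\end{enumerate}
\end{thm}

\subsection{Fourier decay outside sparse frequencies}
The second ingredient is a form of Khalil's flattening theorem~\cite{Kh}; see also \cite{Ts} and \cite[Theorem~3.10]{BY}. We need it uniformly over the measures $\mu^v$ and over all balls. We give a direct proof, which uses no additive combinatorics.

\begin{thm}\label{t:flat}
For every $\eps>0$ there are $\delta,C>0$ such that the following holds. If $v$ is a word, $R\ge1$, and $B\subset\RR^k$ is any ball of radius $R/r_v$, then
\[
\{\xi\in B:\ |\widehat{\mu^v}(\xi)|\ge R^{-\delta}\}
\]
can be covered by at most $CR^\eps$ balls of radius $1/r_v$.
\end{thm}

\section{Proving Theorem \ref{t:vdc} assuming Theorems \ref{t:loj} and \ref{t:flat}}\label{s:proof}

In this section implicit constants may depend on $A$, $s$ and $\eps$. Exponents never depend on $A$.

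\subsection{From slow decay to concentration of two derivatives}
For a smooth $\phi\colon\RR^k\to\RR$, put $J_w(x)=(\nabla\phi_w(x),\nabla^2\phi_w(x))$ and
\[
\cC_n(\phi,t)=\sup_{x\in X}\ \sup_J\ \sum\big\{p_w:\ |w|=n,\ |J_w(x)-J|\le t\big\}.
\]

\begin{prop}\label{p:jets}
For every $\eps>0$ there is $\delta>0$ such that the following holds. If the derivatives of $\phi$ of orders $1,2,3$ are bounded by $A$, then for all $n\ge1$ and $\lambda\ge1$,
\[
\Big|\int e(\lambda\phi)\,d\mu\Big|\ll\lambda^{-\delta}+\lambda^\eps\,\cC_n(\phi,\lambda^{-1/13})^{1/(k+1)} .
\]
Suppose that the system is linear, and let $Z_n$ be the number of distinct matrices $Dg_w$ with $|w|=n$. Then the same bound, with its last term multiplied by $Z_n$, holds for $\int e(\langle b,x\rangle+\lambda\phi(x))\,d\mu(x)$, uniformly in $b\in\RR^k$.
\end{prop}

\begin{proof}
We may assume that $\lambda$ is large. Put $\tau=\lambda^{-1/6}$. By (R2), the derivatives of $\phi_w$ of orders $1,2,3$ are $O(1)$ on $V$. Moreover, $V$ contains every ball of radius $2K\tau$ centred in $X$.

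\emph{Step 1: linearisation.} We have $\mu=\sum p_{wu}\mu^{wu}$, summed over $|w|=n$ and $u\in\cW(\tau^4)$. Each such $u$ has length $\gg\log\lambda$. On $X_u$, the function $\lambda\phi_w$ differs from its linear Taylor polynomial at $x_u$ by $O(\lambda\tau^8)=O(\tau^2)$. Hence \eqref{e:quasi} gives, for some $c>0$,
\begin{equation}\label{e:linearise}
\Big|\int e(\lambda\phi)\,d\mu\Big|\ll\sum_{w,u}p_wp_u\,\big|\widehat{\mu^u}(\lambda\nabla\phi_w(x_u))\big|+\lambda^{-c}.
\end{equation}
Let $C_0\geq1$ be a bound for all the $|\nabla\phi_w|$. Apply Theorem~\ref{t:flat} with $R=C_0\tau^{-2}$, noting that $R/r_u\ge C_0\lambda$. For a suitable $\delta>0$, the set
\[
B_u=\{y:\ |y|\le C_0,\ |\widehat{\mu^u}(\lambda y)|\ge\lambda^{-\delta}\}
\]
is covered by $O(\lambda^\eps)$ balls of radius $1/(\lambda r_u)\ll\tau^2$. Fix such a cover for each $u$.

Regard $w$ and $u$ as independent random words with laws $(p_w)$ and $(p_u)$. The sum in \eqref{e:linearise} is at most $\lambda^{-\delta}$ plus the probability that $\nabla\phi_w(x_u)\in B_u$. We condition on the prefix $v\in\cW(\tau)$ of $u$. It suffices to bound the conditional probability $P_v$, uniformly in $v$.

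\emph{Step 2: several points.} Let $u_0,\dots,u_k$ have the conditional law of $u$, and let them be independent of each other and of $w$. Put $y_j=x_{u_j}\in X_v$. Jensen's inequality in the variable $w$ gives
\begin{equation}\label{e:jensen}
P_v^{k+1}\le\Pr\big(\nabla\phi_w(y_j)\in B_{u_j}\text{ for }j=0,\dots,k\big).
\end{equation}
Put $\kappa=\tau^{1/(2k)}$. Call $(u_0,\dots,u_k)$ \emph{spread} if each $y_j$ with $j\ge1$ has distance at least $\kappa\tau$ from the affine span of $y_0,\dots,y_{j-1}$. This span lies in a hyperplane $H$. If $y_j\in H^{(\kappa\tau)}$, then $X_{u_j}\subset H^{(2\kappa\tau)}$. So Theorem~\ref{t:loj}(1), applied to $\mu^v$, shows that the tuple is spread except with probability $O(\kappa^\alpha)$.

Fix a spread tuple. The matrix $Y$ with columns $(y_j-y_0)/\tau$, $1\le j\le k$, has bounded entries. Also $|\det Y|\ge\kappa^k=\tau^{1/2}$, and hence $|Y^{-1}|\ll\tau^{-1/2}$. Taylor's theorem gives
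\[
\nabla\phi_w(y_j)-\nabla\phi_w(y_0)=\nabla^2\phi_w(y_0)(y_j-y_0)+O(\tau^2).
\]
Choose one ball from the cover of each $B_{u_j}$. There are $O(\lambda^{(k+1)\eps})$ ways to do so. Suppose that, for every $j$, both $\nabla\phi_w(y_j)$ and $\nabla\phi_{w'}(y_j)$ lie in the $j$th chosen ball. Then $(\nabla^2\phi_w(y_0)-\nabla^2\phi_{w'}(y_0))Y=O(\tau)$. It follows that
\[
|J_w(y_0)-J_{w'}(y_0)|\ll\tau^{1/2}=\lambda^{-1/12},
\]
so this distance is at most $\lambda^{-1/13}$. The words $w$ compatible with one choice of balls therefore have total weight at most $\cC_n(\phi,\lambda^{-1/13})$. By \eqref{e:jensen},
\[
P_v^{k+1}\ll\kappa^\alpha+\lambda^{(k+1)\eps}\,\cC_n(\phi,\lambda^{-1/13}).
\]
The first assertion follows after decreasing $\delta$.

In a linear system the function $\langle b,g_w(\cdot)\rangle$ is affine. It creates no error in Step~1, and it shifts the frequency in \eqref{e:linearise} by $\zeta=Dg_w^Tb$. Replace $B_u$ by the union of the sets $\{y:|y|\le C_0,\ |\widehat{\mu^u}(\zeta+\lambda y)|\ge\lambda^{-\delta}\}$ over the at most $Z_n$ values of $\zeta$. Theorem~\ref{t:flat} allows any centre, so this union is covered by $O(Z_n\lambda^\eps)$ balls of radius $O(\tau^2)$. Step~2 is otherwise unchanged.
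\end{proof}

\subsection{Linear systems}

\begin{lma}\label{l:linear}
Suppose that the system is linear. There is $\eta=\eta(\mu,s)>0$ such that the following holds. Let $\psi$ be as in Theorem~\ref{t:vdc}(1), and let $\phi(x)=\langle b',x\rangle+a\psi(x)$ with $|b'|\le1$ and $e^{-\eta n}\le a\le1$. Then $\cC_n(\phi,\theta_0^{5n})\ll e^{-\eta n}$.
\end{lma}

\begin{proof}
We may assume that $n$ is large. Put $\Psi=(|\nabla\phi|^2,\Delta\phi)$ and $s'=2s-2$. The derivatives of $\Psi$ up to order $s'+1$ are bounded. We claim that
\begin{equation}\label{e:type}
\max_{1\le|\gamma|\le s'}|\partial^\gamma\Psi(x)|\gg a^2\qquad(x\in X).
\end{equation}
Some derivative of $\nabla^2\psi$ of order at most $s-2$ is nonzero at $x$. Hence some derivative of the sum of squares $|\nabla^2\psi|^2$ of order at most $2s-4$ is nonzero at $x$. The Taylor coefficients of orders $2,\dots,2s-2$ allowed by the hypotheses on $\psi$ form a compact set, so the largest such derivative is $\gg1$. Now use Bochner's identity
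\[
a^2|\nabla^2\psi|^2=|\nabla^2\phi|^2=\tfrac12\Delta|\nabla\phi|^2-\langle\nabla\phi,\nabla\Delta\phi\rangle .
\]
After at most $2s-4$ differentiations, each term on the right is a bounded multiple of a derivative of $\Psi$ of order between $1$ and $s'$. This proves \eqref{e:type}.

Write $g_w(x)=\rho_wO_wx+t_w$, so that $\rho_w\asymp r_w\ge\theta_0^n$ for $|w|=n$. Since $O_w$ is orthogonal,
\[
\big(|\nabla\phi_w(x)|^2,\ \Delta\phi_w(x)\big)=\rho_w^2\,\Psi(g_w(x)).
\]
Fix $x\in X$, $J$ and $\rho$. Consider the words of length $n$ with $\rho_w=\rho$ and $|J_w(x)-J|\le\theta_0^{5n}$. For any two of them, the values $\Psi(g_w(x))$ differ by $O(\theta_0^{3n})$. Also $\diam X_w\le K\theta_1^n$. So all their sets $X_w$ lie in a single set $\{|\Psi-y|\le C\theta_1^n\}$, and the measure of that set bounds their total weight.

If $\eta$ is small, then $a^2\ge\theta_1^{3^{-s'}n/2}$. By \eqref{e:type}, Theorem~\ref{t:loj}(2) then applies to $F=\Psi-y$ with $t=C\theta_1^n$ and with $s'$ in place of $s$. The ratio $\rho_w$ takes at most $(n+1)^{\#I}$ values, so
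\[
\cC_n(\phi,\theta_0^{5n})\ll(n+1)^{\#I}\,\theta_1^{\beta_{s'}n}.
\]
This is $O(e^{-\eta n})$ for small $\eta$.
\end{proof}

\subsection{Nonlinear systems}
The non-concentration of the distortion $g_w''/g_w'$ is a familiar tool; see \cite{BD,LS}. The first half of the next proof is a standard verification of Dolgopyat's non-integrability condition~\cite{Dol}, as in~\cite{AHW2}.

\begin{lma}\label{l:uni}
Suppose that the system is nonlinear. There is $\eta>0$ such that, for all $x\in X$, $y\in\RR^k$ and $n\ge1$,
\[
\sum\big\{p_w:\ |w|=n,\ |N_w(x)-y|\le\theta_1^{n/3}\big\}\ll e^{-\eta n}.
\]
\end{lma}

\begin{proof}
By (R2) we have $|N_w|\ll1$, and the chain rule gives
\begin{equation}\label{e:cocycle}
N_{wu}=N_u+Dg_u^T\,(N_w\circ g_u).
\end{equation}
Choose a letter $i$ and a word $v$ such that $N_i$ has no zero on $X_v$. Put $a=1^jiv$ and $a'=1^{j+1}v$, two words of the same length $\ell$. Since $N_1=0$, equation \eqref{e:cocycle} gives $N_a-N_{a'}=Dg_v^T(N_i\circ g_v)$. The norm of this vector is bounded below on $X$, independently of $j$. Moreover, $N_{wa}-N_a=O(\theta_1^j)$ for every word $w$, and likewise for $a'$. Fixing a large $j$, we obtain $|N_{wa}-N_{w'a'}|\gg1$ on $X$ for all words $w,w'$. Another use of \eqref{e:cocycle} gives
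\[
|N_{wau}(x)-N_{w'a'u}(x)|\gg r_u\ge\theta_0^{|u|}\qquad\text{for all words }w,w',u .
\]

Let $E$ be the set of words counted in the lemma, and let $n$ be large. There is $c\in(0,1/2)$ such that, whenever $|u|\le cn$, the set $E$ cannot contain both a word ending in $au$ and a word ending in $a'u$. Reveal a random word of length $n$ from right to left, in blocks of length $\ell$. At each of the first $\lfloor cn/\ell\rfloor$ steps, one of the blocks $a,a'$ rules out membership of $E$. By \eqref{e:quasi}, that block has conditional probability at least some fixed $q>0$. So $E$ has weight at most $(1-q)^{\lfloor cn/\ell\rfloor}$.
\end{proof}

\begin{lma}\label{l:nonlinear}
Suppose that the system is nonlinear. There is $\eta=\eta(\mu,s)>0$ such that $\cC_n(\psi,\theta_0^{5n})\ll e^{-\eta n}$ for every $\psi$ as in Theorem~\ref{t:vdc}(3).
\end{lma}

\begin{proof}
Fix $x\in X$, and let $n$ be large. If $|w|=n$ and $|\nabla\psi(g_w(x))|\le\theta_1^{n/2}$, then $|\nabla\psi|\ll\theta_1^{n/2}$ on $X_w$. By Theorem~\ref{t:loj}(2) with $F=\nabla\psi$, such words have total weight $O(\theta_1^{\beta_sn/2})$. We discard them.

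For the remaining words, the identity $|\nabla\psi_w|=|g_w'|\,|\nabla\psi|\circ g_w$ shows that $|\nabla\psi_w(x)|\gg\theta_0^{2n}$. Its logarithmic gradient is
\begin{equation}\label{e:loggrad}
\frac{\nabla^2\psi_w(x)\,\nabla\psi_w(x)}{|\nabla\psi_w(x)|^2}=N_w(x)+O(r_w\theta_1^{-n/2})=N_w(x)+O(\theta_1^{n/2}).
\end{equation}
Suppose that two remaining words satisfy $|J_w(x)-J_{w'}(x)|\le2\theta_0^{5n}$. The Hessians are bounded, and
\[
\Big|\frac{p}{|p|^2}-\frac{p'}{|p'|^2}\Big|=\frac{|p-p'|}{|p|\,|p'|}
\]
for nonzero vectors $p,p'$. Hence the left sides of \eqref{e:loggrad} for $w$ and $w'$ differ by $O(\theta_0^n)$. It follows that $|N_w(x)-N_{w'}(x)|\le\theta_1^{n/3}$, and Lemma~\ref{l:uni} completes the proof.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{t:vdc}]
We may assume that $\lambda$ is large. In case (1), put $\Lambda=\max\{\lambda,|b|\}$ and $\phi(x)=(\langle b,x\rangle+\lambda\psi(x))/\Lambda$. In cases (2) and (3), put $\Lambda=\lambda$ and $\phi=\psi$. Let $n$ be the largest integer with $\theta_0^{5n}\ge\Lambda^{-1/13}$, so that $n\asymp\log\Lambda$.

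In case (1) the coefficient $a=\lambda/\Lambda$ is at least $\Lambda^{-\sigma}$. It is therefore at least $e^{-\eta n}$ if $\sigma$ is small. In all three cases, Lemma~\ref{l:linear} or Lemma~\ref{l:nonlinear} now gives
\[
\cC_n(\phi,\Lambda^{-1/13})\ll\Lambda^{-c}
\]
for some $c=c(\mu,s)>0$. Apply Proposition~\ref{p:jets} with $\Lambda$ in place of $\lambda$ and with $\eps=c/(3k+3)$. In case (2) we use its second assertion, where $Z_n\ll\Lambda^\eps$ because the system is non-expanding. The resulting bound is $O(\Lambda^{-\delta}+\Lambda^{-\eps})$.
\end{proof}

\section{The \L ojasiewicz inequality: Theorem \ref{t:loj}}\label{s:loj}

We first show that the sets $X_w$ are uniformly wide in every direction.

\begin{lma}\label{l:width}
There is $c_1>0$ such that, for every word $w$ and unit vector $\omega$, there are $y,y'\in X_w$ with $\langle\omega,y-y'\rangle\ge c_1r_w$.
\end{lma}

\begin{proof}
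Otherwise there are words $w_n$ and unit vectors $\omega_n$ such that the functions $\Phi_n=\langle\omega_n,g_{w_n}-x_{w_n}\rangle/r_{w_n}$ tend to $0$ on $X$. By (R2), they are bounded in $C^2(V)$, and $|\nabla\Phi_n(x_0)|\asymp1$. A subsequence converges in $C^1$ on a ball about $x_0$. The limit vanishes on the part of $X$ in this ball and has nonzero gradient at $x_0$. This contradicts (R3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loj}]
(1) Fix $\ell$ with $K\theta_1^\ell\le c_1/4$. By Lemma~\ref{l:width}, every $X_v$ has a point at distance at least $c_1r_v/2$ from $H$. Hence there is a word $u$ of length $\ell$ such that $X_{vu}$ misses $H^{(c_1r_v/4)}$. By \eqref{e:quasi}, $p_{vu}/p_v\ge q$ for a fixed $q>0$.

Apply this to the extensions $v$ of $w$ of length $|w|+j\ell$, for $j=0,\dots,m-1$. Here $m$ is the number of integers $j\ge0$ with $c_1\theta_0^{j\ell}/4\ge t$. At each step, a proportion at least $q$ of the remaining weight is carried by cylinders which miss $H^{(tr_w)}$. Thus $\mu^w(H^{(tr_w)})\le(1-q)^m\ll t^\alpha$ for a fixed $\alpha>0$.

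(2) Let $\Phi$ be a real function whose second derivatives are bounded by $A$. For $0<\tau<1$, put $E=\{|\Phi|\le\tau,\ |\nabla\Phi|\ge\tau^{1/3}/l\}$. We claim that
\begin{equation}\label{e:firstorder}
\mu(E)\ll\tau^{\alpha/6}.
\end{equation}
Let $w\in\cW(\tau^{1/2})$ and $x\in E\cap X_w$. For every $y\in E\cap X_w$, Taylor's theorem gives $\langle\nabla\Phi(x),y-x\rangle=O(\tau)$. So $E\cap X_w$ lies within $O(\tau^{2/3})=O(\tau^{1/6}r_w)$ of a hyperplane. Part (1) gives $\mu^w(E)\ll\tau^{\alpha/6}$, and averaging over $w$ proves \eqref{e:firstorder}.

Now put $t_j=t^{3^{-j}}$, so that $t_0<t_1<\dots<t_s$. Let $x\in X$ satisfy $|F(x)|\le t$. Take the least $j$ such that $|\partial^\gamma F(x)|>t_j$ for some $\gamma$ with $|\gamma|=j$. Then $1\le j\le s$. Some component $\Phi$ of some derivative of $F$ of order $j-1$ therefore satisfies
\[
|\Phi(x)|\le t_{j-1},\qquad|\nabla\Phi(x)|\ge t_{j-1}^{1/3}/l .
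\]
There are boundedly many choices of $j$ and $\Phi$. By \eqref{e:firstorder}, each contributes $O(t_{s-1}^{\alpha/6})=O(t^{\beta_s})$.
\end{proof}

\section{Fourier decay outside sparse frequencies: Theorem \ref{t:flat}}\label{s:flat}

We adapt the induction on scales with which Dyatlov and Jin~\cite{DJ}, and Backus, Leng and Tao~\cite{BLT}, prove fractal uncertainty principles. It derives from Dolgopyat's method. We use a high power $p$ in place of the square, and we show that cancellation can fail on only boundedly many frequency cubes at each step.

\begin{proof}[Proof of Theorem~\ref{t:flat}]
We shall choose, in this order, a small $\kappa\in(0,1/(10k))$, an integer $L>\max\{4,1/\theta_0\}$, and an exponent $p\ge2$. Until the last step, implicit constants do not depend on these choices.

Put $t_n=r_vL^{-n}$. Let $\cQ_n$ be the standard grid of half-open cubes of side $\kappa/t_n$. Each cube of $\cQ_{n+1}$ is the union of $L^k$ cubes of $\cQ_n$. For $w\in\cW_v(t_n)$ and $Q\in\cQ_n$, define
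\begin{gather*}
F_w(\xi)=\int e(\langle\xi,x-x_w\rangle)\,d\mu^w(x),\\
\|w\|_Q=\max\Big\{\sup_Q|F_w|,\ \frac{\sup_Q|\nabla F_w|}{8\pi Kt_n}\Big\}.
\end{gather*}
Note that $\|w\|_Q\le1$.

\emph{Step 1: resonant frequencies.} Fix $w\in\cW_v(t_n)$ and $Q^+\in\cQ_{n+1}$. Let $u$ range over $\cW_w(t_{n+1})$, and put $q_u=p_u/p_w$. By (R1) and \eqref{e:quasi}, every $q_u$ is at least some $q=q(L)>0$. We have
\[
F_w=\sum_uq_uz_u,\qquad\text{where }z_u(\xi)=e(\langle\xi,x_u-x_w\rangle)F_u(\xi).
\]
Put $a_u=\|u\|_{Q^+}$ and $a=(\sum_uq_ua_u^2)^{1/2}$. On $Q^+$ we then have
\[
|F_w|\le a,\qquad|\nabla F_w|\le(2\pi Kt_n+8\pi Kt_{n+1})a\le4\pi Kt_na .
\]
Let $c=\kappa^2q/2$, and call $\xi\in Q^+$ \emph{resonant} if $|F_w(\xi)|>(1-c)a$. Every $Q\in\cQ_n$ inside $Q^+$ satisfies $\|w\|_Q\le a$. If $Q$ contains no resonant point, then $\|w\|_Q\le(1-c)a$.

\emph{Step 2: resonant frequencies are close together.} At a resonant point,
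\[
\sum_uq_u|z_u-F_w|^2+\sum_uq_u(a_u^2-|z_u|^2)=a^2-|F_w|^2\le\kappa^2qa^2 .
\]
All terms on the left are non-negative. Hence $|z_u-F_w|\le\kappa a$ and $a_u\le|z_u|+\kappa a\le2a$ for every $u$.

Let $\xi$ and $\xi+\zeta$ both be resonant. Then $|\zeta|\ll\kappa/t_{n+1}$, and $|\nabla F_u|\ll t_{n+1}a$ on $Q^+$. So $F_u(\xi+\zeta)=F_u(\xi)+O(\kappa a)$, and therefore
\[
F_w(\xi+\zeta)=e(\langle\zeta,x_u-x_w\rangle)F_w(\xi)+O(\kappa a)\qquad\text{for every }u .
\]
We have $|F_w(\xi)|>a/2$, and every point of $X_w$ is within $Kt_{n+1}$ of some $x_u$. It follows that
\begin{equation}\label{e:aligned}
|e(\langle\zeta,y-y'\rangle)-1|\ll\kappa\qquad\text{for all }y,y'\in X_w .
\end{equation}
Suppose that $2K|\zeta|r_w>1$, and choose $w'\in\cW_w(1/(2K|\zeta|))$. Lemma~\ref{l:width} gives points $y,y'\in X_{w'}$ with
\[
\frac{c_1\theta_0}{2K}\le\langle\zeta,y-y'\rangle\le\frac12 .
\]
We fix $\kappa$ so small that this contradicts \eqref{e:aligned}. Then any two resonant points are within $1/(2K\theta_0t_n)$ of each other. So at most $C_1$ cubes of $\cQ_n$ contain a resonant point, where $C_1$ does not depend on $L$.

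\emph{Step 3: iteration.} Choose $L$ with $C_1+1\le L^{\eps/2}$, and then choose $p$ with $L^k(1-c)^p\le1$. Steps 1 and 2 and Jensen's inequality give
\[
\sum_{Q\in\cQ_n,\ Q\subset Q^+}\|w\|_Q^p\le(C_1+1)a^p\le L^{\eps/2}\sum_uq_u\|u\|_{Q^+}^p .
\]
Let $m$ be the least integer with $\kappa L^m\ge R$. Iterating the inequality $m$ times, we obtain for every $Q^*\in\cQ_m$ that
\[
\sum_{Q\in\cQ_0,\ Q\subset Q^*}\sup_Q|\widehat{\mu^v}|^p\le L^{m\eps/2}\ll_\eps R^{\eps/2}.
\]
The ball $B$ meets $O(1)$ cubes $Q^*$, and the cubes of $\cQ_0$ have diameter less than $1/r_v$. Markov's inequality now proves the theorem with $\delta=\eps/(2p)$.
\end{proof}

\section{Self-conformal measures and the main theorems}\label{s:conformal}

\subsection{A normal form}
The next proposition lets us treat all attractors at once, including those in curves and spheres. Its proof uses a blow-up argument of a kind familiar from rigidity theorems for conformal attractors~\cite{Kae}.

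\begin{prop}\label{p:normal}
For every conformal IFS on $U\subset\RR^k$ there is a conformal map $h\colon U\to\RR^k$ with the following properties. Write $\tilde g_i=h\circ g_i\circ h^{-1}$ and $\tilde X=h(X)$, and let $M$ be the affine span of $\tilde X$.
\begin{enumerate}
\item If an analytic function on an open subset of $M$ vanishes on a piece of $\tilde X$, then it vanishes on a neighbourhood of that piece in $M$.
\item The restrictions of the $\tilde g_i$ to a suitable neighbourhood of $\tilde X$ in $M$ form a regular system on $M$.
\item If the IFS is not conjugate to linear, this system is nonlinear. Otherwise $h$ may be any conjugacy to a linear IFS, and the system is linear.
\end{enumerate}
\end{prop}

\begin{proof}
We first arrange that $\tilde g_1$ is the restriction of a linear map $T=\rho O$, with $0<\rho<1$ and $O$ orthogonal. If a conjugacy to linear is given, a translation achieves this. In general, let $z$ be the fixed point of $g_1$. It attracts every point of $U$.

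If $k\ge3$, the M\"obius map $g_1$ has a second fixed point $z'\in\RR^k\cup\{\infty\}$, which cannot lie in $U$. Take for $h$ a M\"obius map sending $z$ to $0$ and $z'$ to $\infty$.

If $k\le2$, use the Koenigs coordinate $h=\lim_nT^{-n}(g_1^n-z)$, where $T=Dg_1(z)$. The terms are holomorphic on a complex neighbourhood of $z$, even when $g_1$ is antiholomorphic. They converge geometrically on a small such neighbourhood, by Taylor's theorem. The limit satisfies $Dh(z)=\mathrm{Id}$ and $h\circ g_1=T\circ h$. The formula $h=T^{-n}\circ h\circ g_1^n$ extends it to $U$, and the extension is injective because $g_1$ is.

Now $0\in\tilde X$, so $M$ is a linear subspace. It is nonzero because the maps have no common fixed point. We claim that
\begin{equation}\label{e:rigid}
\text{no piece of $\tilde X$ lies in a $C^1$ submanifold of $\RR^k$ of dimension $<\dim M$.}
\end{equation}
Suppose that a piece lies in a submanifold $S$. The piece contains some $\tilde g_w(\tilde X)$, so $\tilde X\subset S'=\tilde g_w^{-1}(S)$. Let $E$ be the tangent space of $S'$ at $0$. For $x\in\tilde X$ we have $T^nx\in S'$, and hence $\dist(O^nx,E)\to0$. Along a subsequence $O^n\to\mathrm{Id}$, so $x\in E$. Thus $M\subseteq E$, which proves \eqref{e:rigid}.

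(1) If a smooth function on an open subset of $M$ vanishes on a piece of $\tilde X$, then so does its gradient. This follows from \eqref{e:rigid} and the implicit function theorem. By induction, all its derivatives vanish on the piece, and analyticity gives (1).

(2) Let $V\Subset U$ be a set on which (R1) and (R2) hold. Let $\tilde V$ be the union of the connected components of $M\cap h(V)$ which meet $\tilde X$. Apply (1) to the coordinates of $\tilde g_i$ normal to $M$. This shows that $\tilde g_i$ maps each such component into $M$, and therefore into $\tilde V$. Properties (R1) and (R2) persist with the same numbers $r_w$, since $h$ and $h^{-1}$ are smooth near $\overline V$ and $h(\overline V)$. Property (R3) follows from \eqref{e:rigid}.

(3) Only the first sentence needs proof. Suppose that the system is not nonlinear. Then the gradient of $\log|\tilde g_i'|$ along $M$ vanishes on $\tilde X$ for every $i$. By (1), each $|\tilde g_i'|$ is constant on a ball in $M$ contained in $\tilde V$.

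If $k\ge3$, a M\"obius map which is not a similarity has conformal factor $c|x-x'|^{-2}$. This is not constant on any segment, so $\tilde g_i$ is a similarity. If $k\le2$, then $\tilde g_i$ maps the ball into $M$ with constant conformal factor, so it is affine on the ball. By the identity theorem it is a similarity on the connected set $h(U)$. In either case the IFS is conjugate to linear.
\end{proof}

\subsection{Proofs of Theorem \ref{t:conf} and Corollary \ref{c:conf}}

\begin{proof}[Proof of Theorem~\ref{t:conf}]
Use Proposition~\ref{p:normal}. Let $F$ be the restriction of $f\circ h^{-1}$ to a neighbourhood of $\tilde X$ in $M$. Then $\mu_f=(\mu_h)_F$, and $\mu_h$ is a Gibbs measure for a regular system on $M$.

Assume the stated condition on $f$. Put $j=1$ in part (1) and $j=2$ in part (2). For every $x\in\tilde X$ and unit vector $\xi$, some derivative of $F_\xi$ of order at least $j$ is nonzero at $x$. Otherwise $F_\xi$ would be constant, respectively affine, near $x$. By compactness there are $s\geq2$ and $A$ such that $\max_{j\le|\gamma|\le s}|\partial^\gamma F_\xi|\ge1/A$ on $\tilde X$ for all unit vectors $\xi$. Multiply $F$ by a smooth cutoff equal to $1$ near $\tilde X$, and increase $A$ to bound its derivatives. Case (3) or case (1) of Theorem~\ref{t:vdc}, with $b=0$, gives $|\widehat{\mu_f}(\lambda\xi)|\ll\lambda^{-\sigma}$ uniformly in $\xi$.

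Conversely, every piece of $X$ has positive measure. So if $f_\xi$ is constant on a piece, then $\mu_{f_\xi}$ has an atom. By Wiener's lemma, $\widehat{\mu_f}(\lambda\xi)$ does not tend to $0$ as $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conf}]
We apply Theorem~\ref{t:conf} to the identity map. No piece of $X$ lies in a hyperplane, so part (1) covers systems not conjugate to linear. Suppose then that $h$ is a conjugacy to linear. It is not affine, since some $g_i$ is not. If part (2) does not apply, Proposition~\ref{p:normal}(1) gives $\xi\ne0$ such that $\langle\xi,h^{-1}\rangle$ is affine on a ball in $M$.

If $k\le2$ and $M=\RR^k$, this forces $h^{-1}$ to be affine, by the identity theorem and, for $k=2$, the Cauchy--Riemann equations. That is a contradiction. If $k=2$ and $M$ is a line, then $X$ lies in the analytic curve $h^{-1}(M\cap h(U))$, which is the stated exception.

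If $k\ge3$, the non-affine M\"obius map $h^{-1}$ is rational and has a finite limit at infinity. The function $\langle\xi,h^{-1}\rangle$ is then affine wherever it is defined on $M$, and it is bounded near infinity. So it is constant on $M$. This puts $X$ in a hyperplane, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\begin{proof}
A self-similar IFS is a conformal IFS on a large ball. Proposition~\ref{p:normal} applies with $h$ the identity and $M=\RR^k$, so the system is regular and linear. Part (1) is the case $W_f=\{0\}$ of part (2).

(2) Let $E=\{\xi\in\RR^d:f_\xi\text{ is affine}\}$. Write a large frequency as $\xi=\xi'+\xi''$ with $\xi'\in E$ and $\xi''\perp E$. Put $b=\nabla f_{\xi'}\in W_f$ and $\lambda=|\xi''|$. Since $f$ is non-trapped, $|b|\asymp|\xi'|$. Moreover,
\[
|\widehat{\mu_f}(\xi)|=\Big|\int e\big(\langle b,x\rangle+f_{\xi''}(x)\big)\,d\mu(x)\Big| .
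\]
The domain is connected, so for a unit vector $\zeta\perp E$ the function $f_\zeta$ is not affine on any ball. By compactness, after a cutoff, these functions satisfy the hypotheses of Theorem~\ref{t:vdc}(1) with common $s$ and $A$. Let $\sigma$ be the resulting exponent.

If $|b|\le\lambda^{1+\sigma}$, then $|\xi|\ll\lambda^{1+\sigma}$, and Theorem~\ref{t:vdc}(1) gives the required decay. Otherwise $|b|\asymp|\xi|$ and $\lambda<|b|^{1-2c}$, where $1-2c=1/(1+\sigma)$. For $w\in\cW(|b|^{c-1})$, the function $f_{\xi''}$ varies by $O(|b|^{-c})$ on $X_w$. Since $\mu^w=\mu_{g_w}$, we get
\[
|\widehat{\mu_f}(\xi)|\le\sum_{w\in\cW(|b|^{c-1})}p_w\,|\widehat\mu(\rho_wO_w^Tb)|+O(|b|^{-c}).
\]
Each frequency $\rho_wO_w^Tb$ lies in $\bigcup_{O\in G}OW_f$ and has norm $\gg|b|^c$. The hypothesis now gives polynomial decay.

(3) For $\xi\in E$ we have $|\widehat\mu(\nabla f_\xi)|=|\widehat{\mu_f}(\xi)|$. So decay on $W_f$ is necessary. Conversely, suppose that $|\widehat\mu(b)|\ll|b|^{-\sigma'}$ on $W_f$. The maps $O_i^T$ permute the finite orbit of $W_f$, so the semigroup they generate acts transitively on it. Hence there is $\ell$ such that each subspace in the orbit is sent to $W_f$ by some $O_u^T$ with $|u|\le\ell$.

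Let $b$ belong to a subspace $W'$ in the orbit. Stop a random word $w$ as soon as $O_w^TW'=W_f$ or $|w|=n$. For a fixed $q>0$, the probability of stopping without reaching $W_f$ is at most $(1-q)^{\lfloor n/\ell\rfloor}$. Decomposing $\mu$ along the stopped words gives
\[
|\widehat\mu(b)|\ll(\theta_0^n|b|)^{-\sigma'}+(1-q)^{\lfloor n/\ell\rfloor}.
\]
Choose $n$ with $\theta_0^n\asymp|b|^{-1/2}$. This proves polynomial decay on every $W'$ in the orbit, and part (2) applies.
\end{proof}

\section{Open problems}\label{s:open}

\textbf{An exact criterion for partially linear maps.} In Theorem~\ref{t:main}, decay of $\widehat\mu$ on $W_f$ is always necessary, and decay on the union of its $G$-orbit is always sufficient. When the orbit is infinite, we have neither proved nor disproved that decay on $W_f$ alone suffices.
\medskip

\textbf{Uniformity in the linear term.} We expect Theorem~\ref{t:vdc}(2) to hold for expanding systems too, but we have proved it only in the range $|b|\le\lambda^{1+\sigma}$. A test case is $k=3$ and $\psi(x)=x_1^2$, with $b$ parallel to the third axis and $|b|\ge\lambda^2$. Here the Laplacian of the phase is constant, and the length of its gradient is constant up to $O(1)$. So neither of the two invariants in Lemma~\ref{l:linear} gives any information.
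\medskip

\textbf{The size of the exponent.} Our exponents can be traced through the proofs, but we have made no attempt to optimise them. It would be interesting to obtain bounds comparable to those of~\cite{BYq} for arbitrary rotation groups.

\end{document}
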